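# The graph minor theorem is not provable in $\Pi^1_1$-CA

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman, Robertson and Seymour showed in 1987 that the graph minor theorem implies the well-foundedness of $\psi_0(\Omega_\omega)$. We raise this lower bound to $\psi_0(\Omega_\omega^2)$. Hence the theorem is not provable from $\Pi^1_1$-comprehension with full induction. The same unprovability holds for the immersion theorem, for subcubic graphs, and for the graphs excluding any one non-planar minor. This gives a dichotomy: the well-quasi-ordering of the $F$-minor-free graphs is provable in $\Pi^1_1\text{-CA}_0$ if $F$ is planar, and is unprovable in $\Pi^1_1$-CA otherwise.

## 1. Introduction

The strength of a theory of inductive definitions depends on how much transfinite induction it allows. Arai [1] calibrated this dependence for non-iterated definitions, answering questions that arose from independence results for tree embeddings [10]. We study the corresponding question for the graph minor theorem, whose proof combines iterated inductive definitions with transfinite induction.

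Write $G\preceq G'$ if $G$ is a minor of $G'$. The graph minor theorem, GMT, says that $\preceq$ well-quasi-orders the finite graphs. The immersion theorem says the same for weak immersion. Both are due to Robertson and Seymour [8]. Let $\mathrm{GMT}(F)$ be the restriction of GMT to graphs with no $F$ minor.

The theory $\Pi^1_1$-CA is $\Pi^1_1\text{-CA}_0$ with induction on the natural numbers for all formulas. In Buchholz's notation [2], the proof-theoretic ordinals are
$$|\Pi^1_1\text{-CA}_0|=\psi_0(\Omega_\omega),\qquad |\Pi^1_1\text{-CA}|=\psi_0(\Omega_\omega\cdot\varepsilon_0)$$
(see [3] and [7, §§3–4]). In particular, $\Pi^1_1$-CA does not prove $\mathrm{WO}(\psi_0(\Omega_\omega\cdot\varepsilon_0))$. Here $\mathrm{WO}(\theta)$ says that the standard notations below $\theta$ are well-ordered.

### Previous results

- Friedman, Robertson and Seymour [5] proved that GMT implies $\mathrm{WO}(\psi_0(\Omega_\omega))$, using Friedman's gap condition [9]. They also showed that $\Pi^1_1\text{-CA}_0$ proves GMT for each fixed bound on tree-width.
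- That lower bound is exact for bounded tree-width (with all bounds taken together), for planar graphs, and for graphs on any fixed surface. Each of these statements is equivalent to $\mathrm{WO}(\psi_0(\Omega_\omega))$ over $\mathrm{ACA}_0$ [5, 6, 7].
- Krombholz and Rathjen [6, 7] proved GMT and the immersion theorem in $\Pi^1_1\text{-CA}_0$ plus $\Pi^1_3$-induction and $\Pi^1_2$-bar induction. They report $\psi_0(\Omega_\omega^{\omega^\omega})$ as the corresponding ordinal.

Krombholz and Rathjen ask whether the transfinite inductions in the proof of GMT are necessary, and they raise the problem of improving the lower bound. They show that a gap theorem for trees with additional labels is unprovable in $\Pi^1_1$-CA, and they suggest labelled immersion as a possible route to graphs. To my knowledge, the 1987 lower bound has remained the best one for both GMT and the immersion theorem.

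### New results

**Theorem A.** For each $n<\omega$ there is a map $\xi\mapsto G_n(\xi)$, computable uniformly in $n$, from the notations below $\psi_0(\Omega_\omega\cdot\Omega_{n+1})$ to finite simple graphs with no $K_{8n+32}$ minor, such that
$$G_n(\xi)\preceq G_n(\eta)\ \Longrightarrow\ \xi\le\eta .$$
Consequently the maximal order type of the minor relation is at least $\psi_0(\Omega_\omega^2)$, and
$$\mathrm{ACA}_0\vdash \mathrm{GMT}\to\mathrm{WO}(\psi_0(\Omega_\omega^2)).$$

**Theorem B.** Each of the following implies $\mathrm{WO}(\psi_0(\Omega_\omega\cdot\varepsilon_0))$ over $\mathrm{ACA}_0$, and is therefore unprovable in $\Pi^1_1$-CA:

1. $\mathrm{GMT}(F)$, for any fixed non-planar graph $F$;
2. GMT for simple graphs of maximum degree at most 3;
3. the immersion theorem for unlabelled graphs.

Thus the bar induction in the Krombholz–Rathjen upper bound cannot be replaced by any amount of ordinary induction. Also, GMT is strictly stronger than its restrictions to bounded tree-width and to surfaces.

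**Corollary C.** If $F$ is planar, then $\Pi^1_1\text{-CA}_0\vdash\mathrm{GMT}(F)$. If $F$ is not planar, then $\Pi^1_1\text{-CA}\nvdash\mathrm{GMT}(F)$.

The first half of the corollary is known. Excluding a planar graph bounds tree-width by a finitary argument [8, part V], so [5] applies. The second half is Theorem B(1).

### Method

We use three encodings, each of which reflects order.

In §3 we encode ordinals by labelled trees with edge weights, compared by immersion. Storing the coefficient of $\Omega_\omega$ in a vertex label is an idea from [6, 7]. Representing gap labels by sizes of cuts goes back to [5]. Immersions need not respect tree structure, and we overcome this with labels that count down as the weights go up.

In §4 we replace the trees by planar graphs. Each label sits inside many nested cycles, which prevents it from moving independently of the surrounding graph.

In §5 and §6 we remove the labels.

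## 2. Ordinal terms

We use the system $OT$ of [2]. A *term* is a finite, possibly empty, sum of *principal terms* $D_j\alpha$, where $j\le\omega$ and $\alpha$ is a term. We call $j$ the *level* of $D_j\alpha$. The empty sum is $0$. Principal terms are compared lexicographically by $(j,\alpha)$. Sums are compared lexicographically as sequences, a proper initial segment being smaller.

The set $\mathrm{Arg}_k(\xi)$, written $G_k\xi$ in [2], is the union of the sets $\{\gamma\}\cup\mathrm{Arg}_k(\gamma)$ over the summands $D_j\gamma$ of $\xi$ with $j\ge k$. A term is in $OT$ if all sums in it are weakly decreasing and, for each subterm $D_j\gamma$, all elements of $\mathrm{Arg}_j(\gamma)$ are below $\gamma$. From now on, all terms are in $OT$.

Put $\Omega_k=D_k0$. Then $\xi<\Omega_k$ if and only if all summands of $\xi$ have level below $k$.

By [2], $OT$ is well-ordered, and the order type below a term $\xi<\Omega_1$ is obtained by reading $D_j$ as $\psi_j$. The term $\varepsilon=D_0\Omega_1$ denotes $\varepsilon_0$, and the terms below it are those built from $D_0$ alone. The terms
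$$D_0D_\omega\varepsilon,\qquad D_0D_\omega\Omega_{n+1},\qquad D_0D_\omega\Omega_\omega$$
denote $\psi_0(\Omega_\omega\cdot\varepsilon_0)$, $\psi_0(\Omega_\omega\cdot\Omega_{n+1})$ and $\psi_0(\Omega_\omega^2)$ respectively.

We need three elementary facts.

**(O1)** If $\xi_1+\xi_2$ and $\eta_1+\eta_2$ are terms and $\xi_i\le\eta_{\sigma(i)}$ for a permutation $\sigma$ of $\{1,2\}$, then $\xi_1+\xi_2\le\eta_1+\eta_2$. This is monotonicity of the natural sum.

**(O2)** If $\xi<D_0D_\omega\delta$, then every subterm $D_\omega\beta$ of $\xi$ has $\beta<\delta$. Indeed, each summand $D_0\alpha$ of $\xi$ has $\alpha<D_\omega\delta$, and every argument occurring inside $\alpha$ is below $\alpha$. The term $D_\omega\beta$ is a summand of such an $\alpha$ or of such an argument.

**(O3)** Every term below $D_0D_\omega\Omega_\omega$ is below some $D_0D_\omega\Omega_{n+1}$. This follows by comparing first summands.

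For $k<\omega$, a *$k$-step* is one of the following operations:

1. delete some summands, possibly none or all;
2. pass from $D_j\gamma$ to $\gamma$, where $k\le j\le\omega$;
3. pass from $D_j\gamma$ to $D_{j+1}\gamma$, where $k\le j<\omega$.

Steps preserve $OT$, since $\mathrm{Arg}_{j+1}(\gamma)\subseteq\mathrm{Arg}_j(\gamma)$. Write $\xi\Rightarrow_k\eta$ if finitely many $k$-steps lead from $\xi$ to $\eta$. If $k'\ge k$, every $k'$-step is a $k$-step.

**Lemma 1.** If $\xi\Rightarrow_k\eta$ and $\xi,\eta<\Omega_{k+1}$, then $\eta\le\xi$.

*Proof.* This is clear if only steps of the first kind occur. Otherwise the first step of another kind is applied to a summand $D_k\alpha$ of $\xi$. Call a term *tame* if each of its summands $D_j\gamma$ with $j\ge k$ satisfies
$$\mathrm{Arg}_k(\gamma)<\alpha,\qquad \gamma\le\alpha,\qquad (j,\gamma)\ne(k,\alpha).$$
Every $\delta$ with $\mathrm{Arg}_k(\delta)<\alpha$ is tame. It follows that all three kinds of step preserve tameness. Both $\alpha$ and $D_{k+1}\alpha$ are tame, so $\eta$ is tame. Each summand of $\eta$ therefore has level below $k$ or is $D_k\gamma$ with $\gamma<\alpha$. Hence $\eta<D_k\alpha\le\xi$. ∎

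## 3. From terms to weighted trees

A *weighted tree* is a finite tree with at least one edge and integer edge weights $w(e)\ge3$. Let $f:V(S)\to V(T)$ be an injection between weighted trees. The *route* of an edge $uv$ of $S$ is the path in $T$ from $f(u)$ to $f(v)$. We call $f$ an *immersion* if, for every edge $e'$ of $T$,
$$\sum_{e:\ e'\text{ lies on the route of }e}w(e)\ \le\ w(e').\tag{1}$$

Fix $\ell<\omega$. Write each term as $\gamma=h(\gamma)+r(\gamma)$, where $h(\gamma)$ consists of the summands of level $\omega$ and $r(\gamma)<\Omega_\omega$. Let $\lambda(\gamma)$ be the least $j\ge\ell$ with $r(\gamma)<\Omega_{j+1}$. For $\ell\le k\le\lambda(\gamma)$ define the *clock*
$$c_k(\gamma)=\bigl(h(\gamma),\ \lambda(\gamma)-k\bigr).$$
Clocks are ordered lexicographically. Terms are ordered lexicographically by $(h,r)$, so whenever both clocks are defined,
$$\gamma\le\delta\ \Longrightarrow\ c_k(\gamma)\le c_k(\delta).\tag{2}$$

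Given $D_\ell\alpha\in OT$, we define a rooted weighted tree $T_\ell(\alpha)$, drawn with the root at the top. Each non-root node has a *level* $k\ge\ell$, a *value* $\xi<\Omega_{k+1}$, and a *stack* of $k-\ell+1$ clocks. The edge above it has weight $k+3$.

The root has a single child, with level $\ell$, value $D_\ell\alpha$ and stack $(c_\ell(\alpha))$. A node of level $k$ and value $\xi$ falls under exactly one row of the following table. Children keep the level and stack of their parent unless stated otherwise.

| Type | Condition | Datum | Children |
|---|---|---|---|
| leaf | $\xi<\Omega_k$ and $k=\ell$ | $\xi$ | none |
| down | $\xi<\Omega_k$ and $k>\ell$ | $0$ | value $\xi$, level $k-1$, last clock removed |
| sum | $\xi=\pi+\eta\ge\Omega_k$, $\pi$ principal, $\eta\ne0$ | $0$ | values $\pi$ and $\eta$ |
| open | $\xi=D_k\gamma$ and $\lambda(\gamma)\le k$ | $h(\gamma)$ | value $r(\gamma)$ |
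| up | $\xi=D_k\gamma$ and $\lambda(\gamma)>k$ | $0$ | value $D_{k+1}\gamma$, level $k+1$, clock $c_{k+1}(\gamma)$ appended |

The tree is finite. Values become shorter below sum and open nodes. Runs of down nodes and runs of up nodes are finite, and the child of an up node has type up or open.

The *clock of a node* is the last entry of its stack. Its *label* is the triple (type, clock, datum). The root has a sixth type of its own, clock $(0,0)$ and datum $0$. A map *respects labels* if it preserves types and weakly increases clocks and data.

Along a downward path whose nodes all have level at least $k$, values change by $k$-steps. Every value is either a subsum of a subterm of $\alpha$, or is $D_j\gamma$ with $j\ge\ell$ and $\gamma$ a subterm of $\alpha$. Here $\alpha$ counts as a subterm of itself. This gives:

**(L)** Each term occurring in a label of $T_\ell(\alpha)$ is a subsum of a subterm of $\alpha$, and is reachable from $D_\ell\alpha$ by $\ell$-steps. Its summands have level $\omega$ or level below $\ell$.

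**Lemma 2.** Every stack is strictly decreasing.

*Proof.* Consider an up node of level $k$ and value $D_k\gamma$. Its clock is $c_k(\beta)$, introduced at an ancestor of value $D_k\beta$, possibly the node itself. That clock has not been removed since, so all intermediate nodes have level at least $k$. Lemma 1 gives $\gamma\le\beta$. By (2), the appended clock satisfies $c_{k+1}(\gamma)<c_k(\gamma)\le c_k(\beta)$. ∎

**Proposition 3.** If there is a label-respecting immersion $f:T_\ell(\alpha)\to T_\ell(\beta)$, then $\alpha\le\beta$.

*Proof.* Say that a non-root node $v$ of the first tree *enters* a node $v'$ of the second if the path from $f(\text{parent of }v)$ to $f(v)$ runs downward through the edge above $v'$.

Suppose that $v$ enters $v'$ and both have level $k$. By (1), all nodes from $v'$ down to $f(v)$ have level at least $k$. So the stack of $f(v)$ extends that of $v'$, and Lemma 2 gives
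$$\mathrm{clock}(v)\le\mathrm{clock}(f(v))\le\mathrm{clock}(v').\tag{3}$$

*Claim. If $v$ enters $v'$ and they have the same level and stack, then $\mathrm{val}(v)\le\mathrm{val}(v')$.*

We use induction on the height of the subtree at $v$. Let $k$ be the common level and put $u=f(v)$. Equality holds in (3). By Lemma 2, $u$ has the same stack as $v'$, and hence the same level. Lemma 1 gives $\mathrm{val}(u)\le\mathrm{val}(v')$. It remains to show $\mathrm{val}(v)\le\mathrm{val}(u)$.

The edge above $u$ has weight $k+3$, all of which is used by the route of the edge above $v$. No other route uses this edge. As $f$ is injective, every child of $v$ enters a child of $u$. The nodes $v$ and $u$ have the same type, and we treat each type in turn.

- *Leaf.* The values are the data, which $f$ weakly increases.
- *Down.* The children have the same level and stack, so the induction hypothesis applies.
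- *Sum.* All four child edges have weight $k+3$. By (1), the two children of $v$ enter different children of $u$. Apply the induction hypothesis and (O1).
- *Open.* Let the values be $D_k\gamma$ and $D_k\delta$. The data give $h(\gamma)\le h(\delta)$, and the induction hypothesis gives $r(\gamma)\le r(\delta)$. So $\gamma\le\delta$.
- *Up.* Let the values be $D_k\gamma$ and $D_k\delta$. Applying (3) to the children gives $c_{k+1}(\gamma)\le c_{k+1}(\delta)$. If this is strict, then $\gamma<\delta$ by (2). Otherwise the children have the same stack, and the induction hypothesis gives $\gamma\le\delta$.

This proves the claim.

Since $f$ preserves types, it maps root to root. So the child of the first root enters the child of the second, and (3) gives $c_\ell(\alpha)\le c_\ell(\beta)$. If this is strict, apply (2). Otherwise apply the claim. ∎

## 4. From weighted trees to planar graphs

A *model* of $G$ in $G'$ is a family of disjoint, nonempty, connected *branch sets* $B_z\subseteq V(G')$, for $z\in V(G)$, with an edge between $B_z$ and $B_{z'}$ whenever $zz'\in E(G)$. A model exists if and only if $G\preceq G'$. We write $B(Y)$ for the union of the branch sets of the vertices of $Y$.

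Let $T$ be a weighted tree. For a node $v$, let $d=d(v)\ge3$ be the total weight of the edges at $v$. The *gadget* $\Gamma_v$ consists of disjoint cycles
$$C_i=x_{i,1}\,y_{i,1}\,x_{i,2}\,y_{i,2}\cdots x_{i,d}\,y_{i,d}\qquad(0\le i\le d+1)$$
and the edges $y_{i,j}x_{i+1,j}$ for $0\le i\le d$ and $1\le j\le d$. Draw the cycles concentrically, with $C_{d+1}$ outermost. The $d$ *spokes*
$$x_{0,j}\,y_{0,j}\,x_{1,j}\,y_{1,j}\cdots y_{d+1,j}$$
are disjoint paths, each meeting every $C_i$. The *mark* of $v$ is $m_v=x_{0,1}$.

Draw $T$ in the plane and replace each node by its gadget. Replace each edge $uv$ by $w(uv)$ edges running side by side, which join outer ends of spokes of $\Gamma_u$ to outer ends of spokes of $\Gamma_v$. Use every outer end once. The result is a plane graph in which every gadget meets the outer face. Finally, choose an edge of an outermost cycle that lies on the outer face, and subdivide it by two new adjacent vertices $p,q$. These count as vertices of that gadget.

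Call this graph $H(T)$. It is simple, planar and 2-connected, with maximum degree 3. The marks and $p,q$ have degree 2, and $H(T)-\{p,q\}$ is connected.

**Proposition 4.** Let $(B_z)$ be a model of $H(S)$ in $H(T)$ with $p\in B_p$. Suppose that $f:V(S)\to V(T)$ satisfies $m_{f(v)}\in B_{m_v}$ for all $v$. Then $f$ is an immersion.

*Proof.* The map is injective because branch sets are disjoint. Fix an edge $e'$ of $T$. It splits $V(H(T))$ into two connected unions of gadgets, the *sides* $X$ and $X'$. Exactly $w(e')$ edges join the sides.

*Claim. Let $C_i$ be a cycle of $\Gamma_v$ with $1\le i\le d(v)$. Then $B(C_i)$ meets the side containing $m_{f(v)}$.*

Suppose that $m_{f(v)}\in X$ and $B(C_i)\subseteq X'$. The graph $H(S)-C_i$ has two components, an inner one $I$ containing $m_v$ and an outer one $O$ containing $p$. Split $C_i$ into three arcs, each with a neighbour in $I$ and a neighbour in $O$. The images under $B$ of these arcs, of $I$ and of $O$ are five disjoint connected sets. They are pairwise adjacent, except possibly for $B(I)$ and $B(O)$.

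Both $X$ and $p$ meet the outer face. After adding at most one edge, which preserves planarity, $X\cup\{p\}$ is connected. This set avoids $B(C_i)$ and meets both $B(I)$ and $B(O)$. A shortest path in it from $B(I)$ to $B(O)$ completes a $K_5$ minor in a planar graph. This contradiction proves the claim.

For each edge $zz'$ of $H(S)$, fix an edge between $B_z$ and $B_{z'}$. Call an edge of $H(S)$ *crossing* if its chosen edge joins the two sides. Call a vertex of $H(S)$ *crossing* if its branch set meets both sides. Distinct crossing elements use distinct edges between the sides, so there are at most $w(e')$ of them. A connected subgraph with no crossing element has its whole image on one side.

Call a node $v$ *heavy* if each of $C_1,\dots,C_{d(v)}$ in $\Gamma_v$ contains a crossing element. The gadgets of heavy nodes contain at least $\sum_{v\text{ heavy}}d(v)$ crossing elements. This is at least the total weight of the edges of $S$ with a heavy end.

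Now let $uv$ be an edge with no heavy end whose route contains $e'$. Each of $\Gamma_u$ and $\Gamma_v$ has a cycle as in the claim with no crossing element. By the claim, the images of these two cycles lie on opposite sides. The edge $uv$ gives $w(uv)$ disjoint paths in $H(S)$, each consisting of two spokes and the edge joining them. Each path meets both cycles, so it contains a crossing element.

The paths for different edges $uv$ are disjoint, and they avoid the gadgets of heavy nodes. Adding the two counts gives (1). ∎

## 5. Proof of Theorem A

### 5.1 Two facts about models

In a tree-decomposition, an *adhesion set* is the intersection of two adjacent bags. The *torso* of a bag is the graph it induces, with its adhesion sets made complete. The first lemma is standard.

**Lemma 5.** Let $G'$ have a tree-decomposition whose adhesion sets have size at most $c$. For any model of a $(c+1)$-connected graph $K$ in $G'$, some bag meets all branch sets. Their intersections with this bag form a model of $K$ in its torso.

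*Proof.* Consider an edge of the decomposition tree. At most $c$ branch sets meet its adhesion set. The others have a nonempty connected union, which lies strictly on one side. Orient the edge towards that side, and take a sink of the resulting orientation. A branch set missing the sink bag would lie strictly beyond one of its adhesion sets, contrary to the orientation.

A path that leaves this bag re-enters through the same adhesion set. So every connected set that meets the bag intersects it in a set that is connected in the torso. Apply this to each $B_z$, and to $B_z\cup B_{z'}$ for each $zz'\in E(K)$. ∎

**Lemma 6.** Take a model of $G$ in $G'$. Let $Q\subseteq V(G)$ and $Q'\subseteq V(G')$ have the same size, and suppose that $B_z$ meets $Q'$ for all $z\in Q$. Then each such $B_z$ contains exactly one vertex $z'$ of $Q'$. If a component $Y$ of $G-Q$ is adjacent to $z\in Q$, then $B(Y)$ lies in a component of $G'-Q'$ adjacent to $z'$.

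*Proof.* Counting gives the first assertion and shows that $B(Y)$ avoids $Q'$. Both $B(Y)$ and $B(Y)\cup B_z$ are connected, and the latter meets $Q'$ only in $z'$. ∎

### 5.2 Skeletons

Fix $n$. In this section we use only terms in which every subterm $D_\omega\beta$ has $\beta<\Omega_{n+1}$. By (O2), this includes all terms below $D_0D_\omega\Omega_{n+1}$.

A *state* is a pair $(k,\xi)$, with *level* $k$ and *value* $\xi$, such that either

- $k\le n$ and $\xi<\Omega_{k+1}$, or
- $k=n+1$ and each summand of $\xi$ has level at most $n$ or level $\omega$.

For $m<\omega$, let $\overline m$ be the sum of $m$ copies of $D_\omega0$. Each state unfolds into an ordered rooted tree, its *skeleton*, by the following rules.

| Type | Condition on $(k,\xi)$ | Children |
|---|---|---|
| zero$_k$ | $\xi=0$ | none |
| plus$_k$ | $\xi=\pi+\eta$, $\pi$ principal, $\eta\ne0$ | $(k,\pi)$ and $(k,\eta)$ |
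| drop$_k$ | $\xi$ principal of level below $k$ | $(k-1,\xi)$ |
| omega | $k=n+1$ and $\xi=D_\omega\beta$ | $(n,\beta)$ |
| collapse$_k$ | $k\le n$ and $\xi=D_k\alpha$ | one *record* for each node of $T_{n+1}(\alpha)$ |

In the last row $D_{n+1}\alpha\in OT$, so $T_{n+1}(\alpha)$ is defined. The record of a node with label $(\tau,(a,m),b)$ has type record$_\tau$, level $n+2$ and no value. Its three children are
$$(n+1,a),\qquad(n+1,\overline m),\qquad(n+1,b).$$
These are states by (L).

Skeletons are finite. Below $(n+1,\overline m)$ there are finitely many nodes, and those of level at most $n$ have value $0$. Elsewhere values become shorter, by (L) in the collapse case, except at drop nodes, where the level decreases.

**Lemma 7.** Suppose that a downward path in a skeleton runs from $x$ to $z$, both of level $k\le n+1$, and that all its nodes have level at least $k$. Then $\mathrm{val}(z)\le\mathrm{val}(x)$.

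*Proof.* If $k=n+1$, the path descends only through plus nodes, and the assertion is clear. Let $k\le n$. If the path contains the middle child of a record, then $\mathrm{val}(z)=0$.

Otherwise $\mathrm{val}(x)\Rightarrow_k\mathrm{val}(z)$. To see this at a record, note that its parent has value $D_j\alpha$ with $k\le j\le n$. So $D_j\alpha\Rightarrow_kD_{n+1}\alpha$, and (L) supplies the remaining steps. Now apply Lemma 1. ∎

### 5.3 The graphs

There are $4n+13$ types of skeleton node. Number them $1,\dots,4n+13$ and put $t=8n+32$. For type $i$, take the tree consisting of three paths of lengths $1$, $i+1$ and $t-i-3$ with a common end. Its complement is the *hub* of type $i$.

All hubs have $t$ vertices and the same number of edges. They are pairwise non-isomorphic and have no nontrivial automorphisms. Each vertex has at most three non-neighbours, so in any set of at least nine vertices, any two have a common neighbour. In particular, hubs are $(n+6)$-connected.

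Trees are bipartite, so each hub contains a clique of size $4n+16$. Inside this clique fix disjoint sets $P_0,P_1,P_2,P_3$ of size $n+3$, and two further vertices $p,q$.

For $\xi<D_0D_\omega\Omega_{n+1}$, build $G_n(\xi)$ from the skeleton of $(0,\xi)$ as follows.

1. For each node $x$, take a copy $Q_x$ of the hub of its type, with sets $P_i(x)$.
2. Suppose that $x$ is not a collapse node and its $i$th child $x_i$ has level $k$, where $i\ge1$. Add a matching of $k+1$ edges between $P_i(x)$ and $P_0(x_i)$.
3. Suppose that $x$ is a collapse node of value $D_k\alpha$. Add a copy $H_x$ of $H(T_{n+1}(\alpha))$, identifying its vertices $p,q$ and its edge $pq$ with those of $Q_x$. For each node $v$ of $T_{n+1}(\alpha)$, with record $x_v$, add a perfect matching between $P_1(x)$ and $P_0(x_v)$. Also add one edge from $m_v$ to a vertex of $P_0(x_v)$.

Let $G[x]$ be the subgraph induced by the hubs and planar pieces of $x$ and its descendants. It is connected. Moreover:

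**(C)** If $x$ has level $k$ and is neither the root nor a record, then exactly $k+1$ edges leave $G[x]$.

The graph has a tree-decomposition with the following bags:

- each hub $Q_x$;
- in case 2, the bag $P_i(x)\cup P_0(x_i)$, placed between $Q_x$ and $Q_{x_i}$;
- in case 3, the bag $Z_x=V(H_x)\cup P_1(x)$, adjacent to $Q_x$;
- in case 3, the bags $P_1(x)\cup\{m_v\}\cup P_0(x_v)$, placed between $Z_x$ and $Q_{x_v}$.

Adhesion sets have size at most $n+5$. The torso of $Q_x$ is the hub itself. The torso of $Z_x$ becomes the planar graph $H_x$ when the $n+3$ vertices of $P_1(x)$ are deleted. All remaining bags have at most $2n+7$ vertices.

Thus the hubs are the only torsos with a $K_{4n+16}$ minor. No torso has a $K_t$ minor, so by Lemma 5, $G_n(\xi)$ has none.

### 5.4 Minors reflect the order

Fix a model of $G=G_n(\xi)$ in $G'=G_n(\eta)$. We show that $\xi\le\eta$.

**Step 1: hubs map to hubs.** By Lemma 5, for each node $x$ there is a node $\varphi(x)$ of the second skeleton such that the model of $Q_x$ induces a model in $Q_{\varphi(x)}$. The two hubs have equally many vertices and equally many edges, so the induced model is an isomorphism.

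Hence $x$ and $\varphi(x)$ have the same type, and so the same level. Since hubs have no nontrivial automorphisms, the branch set of each vertex of $Q_x$ contains the corresponding vertex of $Q_{\varphi(x)}$. Lemma 6 applies to these two hubs.

**Step 2: nodes other than collapse nodes.** Let $x$ be such a node, possibly a record, and put $y=\varphi(x)$. Let $x_i$ and $y_i$ be their $i$th children. These have a common level $k$. We claim that
$$\mathrm{val}(\varphi(x_i))\le\mathrm{val}(y_i).\tag{4}$$

The only component of $G'-Q_y$ adjacent to $P_i(y)$ is $G'[y_i]$. By Lemma 6, $\varphi(x_i)$ is $y_i$ or a descendant of $y_i$.

The $k+1$ matching edges $zz'$ between $Q_x$ and $Q_{x_i}$ give $k+1$ disjoint connected sets $B_z\cup B_{z'}$. Each meets both $Q_y$ and $Q_{\varphi(x_i)}$. So for every node $u$ on the path from $y_i$ to $\varphi(x_i)$, at least $k+1$ edges leave $G'[u]$. By (C), $u$ has level at least $k$ if it is not a record. Records have level $n+2>k$. Lemma 7 now gives (4).

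**Step 3: collapse nodes.** Let $x$ and $y=\varphi(x)$ be collapse nodes with values $D_k\alpha$ and $D_k\beta$. We claim that there is an immersion $f:T_{n+1}(\alpha)\to T_{n+1}(\beta)$ with
$$\varphi(x_v)=y_{f(v)}\quad\text{for all }v.\tag{5}$$

The graph $Y=G[x]-Q_x$ is a component of $G-Q_x$ adjacent to $p$. The graph $Y'=G'[y]-Q_y$ is the only component of $G'-Q_y$ adjacent to $p$ or $q$. Lemma 6 and the connectedness of branch sets give
$$B(Y)\subseteq Y',\qquad B_p\subseteq Y'\cup\{p\},\qquad B_q\subseteq Y'\cup\{q\}.$$
In particular, $\varphi(x_v)$ lies in the subtree of a unique record child of $y$. Define $f(v)$ so that this child is $y_{f(v)}$.

The perfect matching between $P_1(x)$ and $P_0(x_v)$ gives $n+3$ disjoint connected sets meeting both $Q_y$ and $Q_{\varphi(x_v)}$. For each child $u$ of $y_{f(v)}$, only $n+2$ edges leave $G'[u]$. So $\varphi(x_v)$ is not a proper descendant of $y_{f(v)}$. This proves (5).

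Now restrict the model to $H_x$, and enlarge each $B_{m_v}$ by adding $B(G[x_v])$. The result is a model of $H_x$ in the graph induced by $Y'\cup\{p,q\}$. That graph consists of $H_y$ with each $G'[y_u]$ attached by a single edge at $m_u$.

Apply Lemma 5 with $c=1$ and the bags $V(H_y)$ and $\{m_u\}\cup V(G'[y_u])$. A bag of the second kind cannot meet both $B_p$ and $B_q$, since both would then contain $m_u$. So we obtain a model of $H_x$ in $H_y$, with $p$ in the branch set of $p$.

The enlarged branch set of $m_v$ meets both $H_y$ and $G'[y_{f(v)}]$, so it contains $m_{f(v)}$. By Proposition 4, $f$ is an immersion.

**Step 4: values increase.** We show that $\mathrm{val}(x)\le\mathrm{val}(\varphi(x))$ for every non-record node $x$, by induction on the height of its subtree.

Suppose first that $x$ is not a collapse node. By the induction hypothesis and (4), the value of each child of $x$ is at most that of the corresponding child of $\varphi(x)$. The two nodes have the same type, so the inequality follows, using (O1) for plus nodes.

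Now let $x$ be a collapse node, and take $f$ from Step 3. The records $x_v$ and $y_{f(v)}$ have the same type by (5). The induction hypothesis and (4), applied to their three children, show that $f$ weakly increases both clock components and the datum. So $f$ respects labels. Proposition 3 gives $\alpha\le\beta$, which completes the induction.

Finally let $x$ be the root. Then $\varphi(x)$ has level $0$, and Lemma 7 gives
$$\xi=\mathrm{val}(x)\le\mathrm{val}(\varphi(x))\le\eta .$$

### 5.5 Consequences

An order-reflecting map from an ordinal into a well-quasi-order bounds its maximal order type from below [4]. By (O3), the supremum of our bounds is $\psi_0(\Omega_\omega^2)$.

The proof of order reflection concerns only finite objects. It uses induction on their sizes and never uses the well-foundedness of $OT$. Plane drawings can be coded by rotation systems. The proof therefore goes through in $\mathrm{ACA}_0$, uniformly in $n$.

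By (O3), an infinite descending sequence $(\xi_i)$ below $D_0D_\omega\Omega_\omega$ lies below a single $D_0D_\omega\Omega_{n+1}$. Then $G_n(\xi_i)\not\preceq G_n(\xi_j)$ for all $i<j$, contradicting GMT. This proves Theorem A. ∎

## 6. Proof of Theorem B

We now take $\ell=0$ and consider terms $D_0\alpha<D_0D_\omega\varepsilon$. The labels of $T_0(\alpha)$ are simple enough to be encoded without hubs.

### 6.1 Labels as trees

An *embedding* of rooted trees is an injection that sends the subtrees at distinct children of a node into subtrees at distinct children of its image.

**Lemma 8.** To each 5-tuple of terms below $\varepsilon$ one can computably assign a rooted tree, with at most four children per node, so that embeddability implies coordinatewise inequality.

*Proof.* Let $R(0)$ be a single node. For $\pi$ principal and $\eta\neq0$, let $R(\pi+\eta)$ have the two immediate subtrees $R(\pi)$ and $R(\eta)$. Let $R(D_0\beta)$ have three immediate subtrees, namely $R(\beta)$ and two single nodes.

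We show by induction on the length of $\xi$ that if $R(\xi)$ embeds in $R(\xi')$, then $\xi\le\xi'$. The subtree at any node of $R(\xi')$ is some $R(\zeta)$ with $\xi'\Rightarrow_0\zeta$. By Lemma 1 we may therefore assume that root maps to root. The case $\xi=0$ is trivial.

If $\xi=\pi+\eta$, both immediate subtrees have more than one node. So $\xi'$ is also a sum, and the induction hypothesis and (O1) apply. If $\xi=D_0\beta$, then $\xi'=D_0\beta'$, and $R(\beta)$ embeds in $R(\beta')$ or in a single node. In both cases $\beta\le\beta'$.

For a tuple $(\xi_1,\dots,\xi_5)$, let $R_6$ be a single node. For $i\le5$, let $R_i$ have four immediate subtrees, namely $R(\xi_i)$, $R_{i+1}$ and two single nodes. Assign $R_1$ to the tuple.

An embedding between two such trees maps the five nodes with four children to the corresponding five nodes, in order. So it embeds each $R(\xi_i)$ in $R(\xi_i')$ or in a single node. Hence $\xi_i\le\xi_i'$. ∎

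Number the six types of §3 by $0,\dots,5$. By (L) and (O2), each term $a$ in a label of $T_0(\alpha)$ is a sum of terms $D_\omega\beta$ with $\beta<\varepsilon$. Replacing these $D_\omega$ by $D_0$ gives a term $a^*<\varepsilon$, and the map $a\mapsto a^*$ is strictly increasing. Identify natural numbers with sums of copies of $D_00$.

To a node $v$ with label $(i,(a,m),b)$, assign the tree $R_v$ of the tuple
$$(i,\ 6-i,\ a^*,\ m,\ b^*).$$
Let $R_p$ be the tree of $(6,0,0,0,0)$. By Lemma 8, an embedding of $R_v$ in $R_u$ forces equal types and weakly increasing clock and datum. There is no embedding in either direction between $R_p$ and any $R_v$.

### 6.2 The graphs

Let $N$ be one of two graphs with distinguished vertices $z_0,\dots,z_4$:

- $K_5$, with all its vertices distinguished; or
- $K_{3,3}$ with five edges subdivided once, the new vertices being distinguished.

Both are 2-connected and non-planar.

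For a rooted tree $R$ with at most four children per node, form $N(R)$ from copies $N_x$ of $N$, one for each node $x$. If $y$ is the $i$th child of $x$, join $z_i$ in $N_x$ to $z_0$ in $N_y$.

Form $G_N(\alpha)$ from $H=H(T_0(\alpha))$ by attaching $N(R_v)$ at each mark $m_v$, and $N(R_p)$ at $p$. Each attachment is a single edge to $z_0$ in the root copy of $N$. The blocks of $G_N(\alpha)$ are $H$, copies of $N$, and single edges.

**Proposition 9.** If $G_N(\alpha)\preceq G_N(\beta)$, then $\alpha\le\beta$.

*Proof.* Fix a model and put $H'=H(T_0(\beta))$. Apply Lemma 5 to the decomposition of $G_N(\beta)$ into blocks. Every model of $H$ induces a model in $H'$, because $H$ has more vertices than any other block. By non-planarity, the model of each $N_x$ induces one in some copy $N_{\varphi(x)}$. Lemma 6 applies to these two copies.

The components of $G_N(\alpha)-N_x$ are attached at distinct vertices of $N_x$. Each component of $G_N(\beta)-N_{\varphi(x)}$ is adjacent to just one vertex of $N_{\varphi(x)}$. By Lemma 6, distinct components go into distinct components, and the one containing $H$ goes into the one containing $H'$.

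So $\varphi$ sends the subtrees at distinct children of $x$ into subtrees at distinct children of $\varphi(x)$. Thus $\varphi$ embeds each attached tree in an attached tree of $G_N(\beta)$. By §6.1, $R_p$ goes into $R_p$, and each $R_v$ goes into some $R_{f(v)}$, where $f$ respects labels.

Enlarge the branch sets of $p$ and of the marks by the images of the graphs attached to them. The resulting model of $H$ induces a model in $H'$. Each enlarged set meets both $H'$ and the attached graph containing the image of its tree. It therefore contains the vertex at which that graph is attached.

Hence the branch set of $p$ contains $p$, and that of $m_v$ contains $m_{f(v)}$. Propositions 4 and 3 give $\alpha\le\beta$. ∎

As in §5.5, this proof goes through in $\mathrm{ACA}_0$. If either family $\{G_N(\alpha)\}$ is well-quasi-ordered, then the principal terms below $D_0D_\omega\varepsilon$ are well-ordered. In $\mathrm{ACA}_0$, the weakly decreasing finite sequences over a well-order are well-ordered lexicographically. We obtain $\mathrm{WO}(\psi_0(\Omega_\omega\cdot\varepsilon_0))$.

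It remains to see that each statement of Theorem B implies that one of the two families is well-quasi-ordered.

1. A 2-connected minor of a graph is a minor of one of its blocks. So the first family has no $K_{3,3}$ minor, and the second has no $K_5$ minor. By Wagner's theorem, a non-planar $F$ has one of these two minors. One of the families therefore excludes $F$.
2. The graphs of the second family are simple and have maximum degree 3.
3. These graphs also have minimum degree at least 2. In a weak immersion between two of them, an internal vertex of one path cannot lie on another path or be the image of a vertex, since either would require degree at least 4. So the immersion gives a subdivision, and hence a minor. ∎

## 7. What remains open

This paper proves lower bounds only. The exact ordinal of the graph minor theorem now lies between $\psi_0(\Omega_\omega^2)$ and the upper bound $\psi_0(\Omega_\omega^{\omega^\omega})$ reported in [7]. I conjecture that the lower bound is exact, so that GMT is equivalent to $\mathrm{WO}(\psi_0(\Omega_\omega^2))$ over $\mathrm{ACA}_0$.
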